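\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sol}{\mathcal S}

\title{Failure of the Miranda--Agmon maximum principle in a Jordan domain and uniform gradient estimates for biharmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a Jordan domain in which the Miranda--Agmon maximum principle fails and in which the biharmonic Dirichlet problem has no classical solution for some $C^1$ data. We also prove gradient estimates with constants independent of the domain. They hold for $C^{1,\mathrm{Dini}}$ data in simply connected domains, and for $C^{1,\alpha}$ data in arbitrary plane domains exactly when $\alpha>1/2$.
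\end{abstract}
\noindent{\bf Math. Class. 31A30, 35J40, 35B50, 35B27, 76D07}

\section*{Introduction}

Let $\Omega$ be a bounded domain of $\R^2$ and let $\varphi\in C^1(\R^2)$. A \emph{classical solution} of the biharmonic Dirichlet problem with data $\varphi$ is a function $u$ such that
\begin{equation}\label{DP}
\Delta^2u=0\ \text{ in }\Omega,\qquad u-\varphi\to0\ \text{ and }\ \nabla u-\nabla\varphi\to0\ \text{ at }\partial\Omega .
\end{equation}
For the Laplacian, the maximum principle holds in every domain, and by a theorem of Lebesgue \cite{Le} the Dirichlet problem with continuous data is solvable in every Jordan domain. For $\Delta^2$, the role of the maximum principle is played by the Miranda--Agmon inequality
\begin{equation}\label{MA}
\|\nabla u\|_{L^\infty(\Omega)}\le C_\Omega\|\nabla\varphi\|_{L^\infty(\R^2)} .
\end{equation}
It is usually written with the smaller quantity $\|\nabla u\|_{L^\infty(\partial\Omega)}$ on the right. The weaker form (\ref{MA}) is the appropriate one for a rough boundary, along which the gradient need not control the differences of the boundary values.

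Miranda \cite{Mi} proved this principle, and the solvability of (\ref{DP}), in smooth plane domains. Agmon \cite{Ag} treated general operators in smooth domains of any dimension. The principle was extended to domains with conical points by Maz'ya and Plamenevskii \cite{MP}, and to Lipschitz domains of dimension two and three by Pipher and Verchota \cite{PV1,PV2}. In higher dimensions it can fail in Lipschitz domains, but it holds in quasiconvex ones, see \cite{Zh}. Without any assumption on the domain, Mayboroda and Maz'ya \cite{MM1,MM2} proved in dimensions two and three that the solution of $\Delta^2u=f\in C_c^\infty(\Omega)$ with zero boundary data has a bounded gradient. Whether the maximum principle itself extends to general domains is recorded as unknown in \cite{MM1}, with a reference to Problem 4.3, p.~275, of Ne\v{c}as' book \cite{Ne}; see also the survey \cite{BM}. Our main result shows that it does not, even for simply connected plane domains.

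\begin{thm}\label{t1}
There is a Jordan domain $\Omega$ for which (\ref{MA}) holds with no constant $C_\Omega$, even for smooth $\varphi$. For this domain there is $\varphi\in C^1(\R^2)$ such that (\ref{DP}) has no solution.
\end{thm}

Our second result describes what remains true. No regularity of the boundary is assumed in it.

\begin{thm}\label{t2}
Let $\Omega\subset B(0,1)$ be a domain. Below, $C$ is an absolute constant and $C_\alpha$ depends only on $\alpha$.
\begin{enumerate}[i)]
\item If $u$ is biharmonic in $\Omega$ and tends to $0$ at $\partial\Omega$, then
$$\|\nabla u\|_{L^\infty(\Omega)}\le C\limsup_{x\to\partial\Omega}|\nabla u(x)| .$$
\item If $\Omega$ is simply connected and the modulus of continuity $\omega$ of $\nabla\varphi$ satisfies the Dini condition, then (\ref{DP}) has a unique solution, and
$$\|\nabla u-\nabla\varphi\|_{L^\infty(\Omega)}\le C\int_0^1\omega(t)\,\frac{dt}t .$$
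\item If $\frac12<\alpha\le1$ and $\varphi$ is smooth, then the biharmonic function $u\in\varphi+H^2_0(\Omega)$ satisfies
$$\|\nabla u-\nabla\varphi\|_{L^\infty(\Omega)}\le C_\alpha[\nabla\varphi]_{C^{\alpha}(\R^2)} .$$
\end{enumerate}
\end{thm}

The range of $\alpha$ in iii) is optimal: proposition \ref{sharp} shows that the estimate is false for $\alpha=\frac12$. By i), the failure in theorem \ref{t1} is caused by the boundary values of $u$ and not by its normal derivative. By ii), it disappears under a very mild continuity assumption on $\nabla\varphi$.

The proof of theorem \ref{t1} alternates two modifications of the boundary on finer and finer scales. A corrugation reduces the normal derivative needed to produce a given solution, at the cost of a larger tangential derivative. Small openings into cavities then reduce the tangential derivative again, at a negligible cost. The proof of theorem \ref{t2} rests on Miranda's function $|\nabla u|^2-u\Delta u$. We show that an upper bound for this function controls the gradient in any domain. We then test its equation against a Green potential, distinguishing the scales at which the complement of $\Omega$ is thick from those at which it is close to a circle. The last section gives the consequences for Stokes flows.

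\section{Preliminaries}

We write $d(x)=\mathrm{dist}(x,\R^2\setminus\Omega)$ and $\partial=\frac12(\partial_1-i\partial_2)$. Functions are real valued and normals point inwards.

\subsection{Variational and classical solutions}

For $\varphi\in H^2(\Omega)$, let $\Sol_\Omega\varphi$ be the unique biharmonic function in $\varphi+H^2_0(\Omega)$. It minimizes $\int_\Omega|\nabla^2u|^2$ in this class, so it is given by an orthogonal projection. Hence, if $\Omega_j$ increases to $\Omega$, then $\Sol_{\Omega_j}\varphi\to\Sol_\Omega\varphi$ in $C^\infty_{loc}(\Omega)$. The $\Omega_j$ can be chosen smooth, and they can be chosen to be Jordan domains if $\Omega$ is simply connected. We shall also use the interior estimate
\begin{equation}\label{int}
|\nabla z(x)|+d(x)|\nabla^2z(x)|\le C\sup_{B(x,d(x)/2)}\Big(\frac{|z|}d+d^3|\Delta^2z|\Big).
\end{equation}

\begin{lem}\label{classical}
If $\Omega$ is bounded and simply connected and $\varphi\in C^\infty(\R^2)$, then $\Sol_\Omega\varphi$ is a classical solution.
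\end{lem}

\begin{proof}
Let $z=\Sol_\Omega\varphi-\varphi$, extended by zero. Every circle centered at a point $p\in\partial\Omega$ meets $\R^2\setminus\Omega$. Wirtinger's inequality on these circles, applied to functions of $C_c^\infty(\Omega)$ and to their gradients, and Sobolev's inequality give
$$\|z\|_{L^\infty(B(p,r))}\le Cr\|\nabla^2z\|_{L^2(B(p,r))}.$$
Thus $z/d\to0$ at $\partial\Omega$, and $\nabla z\to0$ by (\ref{int}).
\end{proof}

\subsection{Miranda's function}

Following Miranda \cite{Mi}, we set $P[z]=|\nabla z|^2-z\Delta z$. A direct computation gives
\begin{equation}\label{mir}
\Delta P[z]=2|\nabla^2z|^2-(\Delta z)^2-z\Delta^2z=16|\partial^2z|^2-z\Delta^2z .
\end{equation}
Where $z>0$ we also have $P[z]=-z^2\Delta\log z$. This allows an argument in the spirit of the Ahlfors--Schwarz lemma \cite{Ah}.

\begin{lem}\label{schwarz}
Let $\Omega$ be a bounded domain and let $z\in C^\infty(\Omega)$ satisfy $\sup|z|/d<\infty$, $P[z]\le A^2$ and $d^3|\Delta^2z|\le A$. Then $|z|/d+|\nabla z|\le CA$, with $C$ absolute.
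\end{lem}

\begin{proof}
By (\ref{int}) it suffices to bound $|z|/d$. If this is impossible, there are $\Omega_j$ and $z_j$ with $\sup|z_j|/d=1$ and $A_j\to0$. The hypotheses are invariant under rigid motions, under $z\mapsto-z$ and under $z\mapsto z(\lambda\,\cdot)/\lambda$. So we may assume that $B(e_1,1)\subset\Omega_j$, $0\in\partial\Omega_j$ and $z_j(e_1)\to1$. Since $|z_j(x)|\le|x|$, a subsequence converges in $C^2_{loc}(B(e_1,1))$ to a biharmonic function $v$ with
$$v(x)\le|x|,\qquad v(e_1)=1,\qquad P[v]\le0 .$$
Near $e_1$ the function $\log(v/|x|)$ is subharmonic, and it has a maximum at $e_1$. Hence $v=|x|$ near $e_1$. This is absurd, since $\Delta^2|x|=|x|^{-3}$.
\end{proof}

\noindent{\it Proof of theorem \ref{t2}, i).}
Let $A$ be the upper limit, which we may assume finite. Integrating along the segment to a nearest boundary point, we get $|u|\le(A+o(1))d$ as $d\to0$. By (\ref{int}), the upper limit of $P[u]$ at $\partial\Omega$ is at most $CA^2$. Since $P[u]$ is subharmonic by (\ref{mir}), we have $P[u]\le CA^2$ in $\Omega$, and lemma \ref{schwarz} applies.\hfill$\square$

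\medskip
In particular, classical solutions are unique in every bounded domain. The next lemma says when the positive term in (\ref{mir}) controls $P[z]$.

\begin{lem}\label{coer}
Let $B$ be a disc of radius $\rho$, let $z\in C^{1,1}(\overline B)$ and let $\eta>0$. Assume one of the following.
\begin{enumerate}[a)]
\item Every circle in $B$ concentric with $B$ contains a point where $z$ and $\nabla z$ vanish.
\item The zero set of $z$ in $B$ is not contained in the $\eta\rho$-neighborhood of any circle or line.
\end{enumerate}
Then $|B|^{-1}\int_B|P[z]|\le C\int_B|\partial^2z|^2$, where $C$ is absolute in case a) and depends only on $\eta$ in case b).
\end{lem}

\begin{proof}
We may take $B=B(0,1)$. Let $e=\|\partial^2z\|_{L^2(B)}$. Since $z$ is real and $\partial\Delta z=4\bar\partial\partial^2z$, we have $\|\nabla\Delta z\|_{H^{-1}(B)}\le Ce$. Ne\v{c}as' inequality \cite{Ne} states that $\|f\|_{L^2(B)}\le C\|\nabla f\|_{H^{-1}(B)}$ when $f$ has mean zero. Together with Poincar\'e's inequality it gives $q=a|x|^2+b\cdot x+c$ such that $\|z-q\|_{H^2(B)}\le Ce$. It remains to show that the coefficients of $q$ are at most $Ce$, for then $\|z\|_{H^2(B)}\le Ce$.

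In case a), choose one circle with radius in $(\frac18,\frac14)$ and one with radius in $(\frac12,1)$ on which $|z-q|+|\nabla(z-q)|\le Ce$. Then $|q|+|\nabla q|\le Ce$ at two points at distance at least $\frac14$, and this bounds $a$, $b$ and $c$.

In case b), $|q|\le Ce$ on the zero set $Z$ of $z$. A nonzero function of the form of $q$ vanishes only on a subset of a circle or line. By compactness of the unit sphere of this four-dimensional space, b) implies that $\sup_Z|q|\ge c_\eta(|a|+|b|+|c|)$.
\end{proof}

\subsection{Periodic modifications of a boundary}

A \emph{cell} is a domain $G$ of the $(x,y)$-plane, invariant under $x\mapsto x+2\pi$ and $x\mapsto-x$, bounded by a single smooth embedded curve, and such that $\{y>T\}\subset G\subset\{y>-T\}$ for some $T$. Given smooth periodic functions $\psi,c$ on $\partial G$, there is a unique periodic biharmonic function $V$ in $G$ with $V=\psi$ and $\partial_nV=c$ on $\partial G$, and with $\nabla^2V$ square integrable over a period. It is obtained by minimizing this energy. Its Fourier expansion in $\{y>T\}$ shows that $V=my+m'+O(e^{-y/2})$, with the same decay for all derivatives of the remainder. We call $m=m(\psi,c)$ the \emph{slope} of the data. The slope of data which are odd in $x$ is zero.

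Let $D$ be a smooth Jordan domain. Near $\partial D$ we use the coordinates $(s,t)$, where $s$ is the arc length of the nearest point of $\partial D$ and $t$ is the signed distance, positive in $D$. For $\delta=|\partial D|/(2\pi j)$, with $j$ a large integer, let $D_\delta$ be the smooth Jordan domain which is given near $\partial D$ by $(s,t)/\delta\in G$ and which agrees with $D$ elsewhere. For a periodic function $W$ on $\overline G$ or on $\partial G$ we write $W^\delta=W(s/\delta,t/\delta)$. The following lemma is proved by the usual method of boundary layer correctors, see for instance \cite{JM}.

\begin{lem}\label{hom}
Let $f,k_1,\dots,k_r\in C^\infty(\partial D)$, and let $(\psi_i,c_i)$ be data on $\partial G$ with slopes $m_i$. Let $u_\delta$ be biharmonic in $D_\delta$, with boundary values and normal derivative
$$f_\delta=f(s)+\delta\sum_{i=1}^rk_i(s)\psi_i^\delta,\qquad b_\delta=\sum_{i=1}^rk_i(s)c_i^\delta .$$
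As $\delta\to0$, $u_\delta$ converges locally uniformly in $D$ to the biharmonic function $u$ with boundary values $f$ and normal derivative $b=\sum m_ik_i$.
\end{lem}

\begin{proof}
Let $(n_1,n_2)$ be the normal of $G$. Put $k_0=f'$ and $(\psi_0,c_0)=(0,-n_1)$. These data are odd, so $m_0=0$. Let $V_i$ be the solutions in $G$ and let $W_i=V_i-m_iy$. Extend $u$ smoothly across $\partial D$, fix a cut-off $\chi(t)$ equal to $1$ near $0$, and set
$$U=u+\delta\chi(t)\sum_{i=0}^rk_i(s)W_i^\delta .$$
On $\partial D_\delta$ we have $t=O(\delta)$ and $u=f+tb+O(\delta^2)$, so $U=f_\delta+O(\delta^2)$. In the orthonormal frame given by the coordinates $(s,t)$, the normal of $D_\delta$ is $(n_1^\delta,n_2^\delta)+O(\delta)$, and
$$\nabla U=(f',0)+\sum_{i=0}^rk_i(\nabla V_i)^\delta+O(\delta).$$
Hence $\partial_nU=b_\delta+O(\delta)$. Each differentiation of these two errors along $\partial D_\delta$ costs a factor $\delta^{-1}$, and the curves $\delta^{-1}\partial D_\delta$ have uniformly smooth collars. So the errors can be removed by adding to $U$ a function with bounded Hessian, supported in a collar of area $O(\delta)$. Its $H^2$ norm is $O(\sqrt\delta)$.

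Since $\Delta^2W_i=0$, the terms of order $\delta^{-3}$ in $\Delta^2U$ cancel. Thus $|\Delta^2U|\le C\delta^{-2}e^{-t/(4\delta)}+C\delta$ near $\partial D$, and $\Delta^2U=0$ elsewhere. Any $w\in H^2_0(D_\delta)$, extended by zero, vanishes for $t\le-T\delta$, so
$$|w(s,t)|\le(t+T\delta)^{3/2}\|\partial_t^2w(s,\cdot)\|_{L^2}\qquad(t\ge-T\delta).$$
It follows that $|\int w\,\Delta^2U|\le C\sqrt\delta\,\|\nabla^2w\|_{L^2}$. The energy estimate now gives $\|u_\delta-U\|_{H^2(D_\delta)}=O(\sqrt\delta)$, and $U-u=O(\delta)$.
\end{proof}

\section{Proof of theorem \ref{t1}}

We first explain why cavities are useful. In the half-plane, $V=y$ has boundary value $0$, normal derivative $1$ and slope $1$. Suppose that we want to leave a proportion $\theta$ of the boundary free for large tangential derivatives, by setting the normal derivative to zero there. The slope then drops to $1-\theta$. If instead we open this part of the wall into a cavity, the function $y$ can be continued through the opening, and the slope drops only by $o(\theta)$. This smaller loss can be afforded about $1/\theta$ times.

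For $\alpha,\beta>0$, let $\mathcal C(\alpha,\beta)$ be the set of triples $(D,f,b)$, where $D$ is a smooth Jordan domain containing the closed unit disc and $f,b\in C^\infty(\partial D)$ satisfy
$$\mathrm{Lip}(f)<1,\qquad |b|<\beta,\qquad |f'|<\alpha\ \text{ on }\mathrm{supp}\,b .$$
Here $f'$ is the derivative with respect to arc length, while $\mathrm{Lip}$ refers to the \emph{Euclidean} distance. Let $u$ be the biharmonic function in $D$ with boundary values $f$ and normal derivative $b$, and set
$$\Theta(\alpha,\beta)=\sup_{\mathcal C(\alpha,\beta)}|u(0)-u(e_1)|\in[0,\infty].$$
This quantity is nondecreasing in both variables. The multiples of $4-|x|^2$ on $B(0,2)$ show that
\begin{equation}\label{low}
\Theta(\alpha,\beta)\ge\beta/4 .
\end{equation}

We shall apply lemma \ref{hom} with functions $\psi_i$ which depend only on $x$. Then $f_\delta$ depends only on $s$, and its derivative in $s$ is $p(s,s/\delta)+O(\delta)$, where
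$$p(s,x)=f'(s)+\sum_ik_i(s)\psi_i'(x).$$
Since $|\nabla s|\le1+C|t|$, the derivative of $f_\delta$ along $\partial D_\delta$ is at most $|p(s,s/\delta)|+O(\delta)$ in absolute value. Moreover,
\begin{equation}\label{lip}
\mathrm{Lip}(f)<1\ \text{ and }\ \max|p|<1\quad\Longrightarrow\quad\mathrm{Lip}(f_\delta)<1\ \text{ for small }\delta .
\end{equation}
Indeed, for two points at distance at most $r$, with $r$ small, integration along the segment between them bounds the difference quotient by $\max|p|+C(r+\delta)$. For two points at distance at least $r$ the quotient is at most $\mathrm{Lip}(f)+C\delta/r$. We choose first $r$ and then $\delta$.

\medskip
\noindent{\bf Step 1: Corrugation.} {\it For every $B>0$ there is $q\in[\frac14,1)$ such that}
\begin{equation}\label{corr}
\Theta(\tfrac14,\beta)\le\Theta(\tfrac12,q\beta)\qquad\text{for }0<\beta\le B .
\end{equation}

Fix $\eps=1/(8B)$. On the cell $G=\{y>h\cos x\}$ consider the biharmonic function
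$$V=y+\eps(1+y)e^{-y}\cos x ,$$
whose slope is $1$. As $h\to0$, its boundary value is $\psi(x)=(\eps+h)\cos x+O(h^2)$ in $C^1$. On $\partial G$ we have
$$\nabla V=(-\eps\sin x,\ 1-\eps h\cos^2x)+O(h^2),\qquad n=(h\sin x,1)+O(h^2),$$
so $c=\partial_nV=1-\eps h+O(h^2)$. Fix $h>0$ so small that $|\psi'|\le2\eps$ and $\frac14\le c\le q$ for some $q<1$.

Given $(D,f,b)\in\mathcal C(\frac14,\beta)$, apply lemma \ref{hom} with the data $(\psi,c)$ and the coefficient $k_1=b$. Then $|p|<\frac14+2\eps B=\frac12$ for $s\in\mathrm{supp}\,b$, and $p=f'$ elsewhere. By (\ref{lip}), $(D_\delta,f_\delta,b_\delta)\in\mathcal C(\frac12,q\beta)$ for small $\delta$. Since $u_\delta\to u$, we obtain (\ref{corr}).

\medskip
\noindent{\bf Step 2: A cell with a cavity.} {\it For small $\theta>0$ there are a cell $G$ and a smooth periodic function $c$ on $\partial G$ such that $|c|\le1$, $c$ is supported in $\{\theta\le|x|\le\pi\}$ modulo $2\pi$, and}
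\begin{equation}\label{slope}
m_\theta:=m(0,c)=1+o(\theta)\qquad\text{as }\theta\to0 .
\end{equation}

We describe everything in the period $|x|\le\pi$. Fix a smooth bounded convex domain $Q\subset\{|x|<2,\ y<0\}$, symmetric in $x$, which contains the lower half of the unit disc. Let $\tau=\theta^2$, and let $\rho$ be the distance to the two points $(\pm\theta,0)$. The cell $G$ is the union of the half-plane $\{y>\tau\}$, the cavity $Q-(0,\tau)$ and the opening $\{|x|<\theta,\ |y|\le\tau\}$. We make it smooth by rounding off, symmetrically and within $\{\rho<2\tau\}$, the corners of the two walls $\{|x|\ge\theta,\ |y|\le\tau\}$.

Let $\Xi$ be a smooth odd function equal to $1$ on $[1,\infty)$. Set
$$S=\Xi\Big(\frac{\theta y}{\theta^2-x^2}\Big)\ \text{ for }|x|<\theta,\qquad S=\mathrm{sign}\,y\ \text{ for }|x|\ge\theta .$$
Away from the rays $\{|x|\ge\theta,\ y=0\}$ this function is smooth, and $|\nabla^jS|\le C_j\rho^{-j}$. Let $\zeta=\zeta_1\zeta_2$ be a product of two cut-offs with values in $[0,1]$. The first is a fixed function of $\rho/\tau$, equal to $0$ for $\rho\le3\tau$ and to $1$ for $\rho\ge4\tau$. The second is equal to $1$ outside the cavity. In the cavity it is a fixed function, equal to $1$ on $B(0,\frac14)$ and supported in $B(0,\frac12)$. We define
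$$F=\zeta\,(y-\tau S),\qquad c=\partial_nF .$$
Then $F=0$ on $\partial G$. On the upper and lower faces of the walls $c=\pm\zeta$, and elsewhere $c=0$. So $c$ has the required bound and support. The bounds on $S$ show that $\int|\nabla^2F|^2\le C$ over a period, uniformly in $\theta$. By minimality the same holds for the solution $V$ with data $(0,c)$.

Extend $V-F$ by zero and put $Z_\theta(x,y)=\theta^{-1}(V-F)(\theta x,\theta y)$. We claim that $Z_\theta\rightharpoonup0$ in $H^2_{loc}(\R^2)$. The Hessian of $Z_\theta$ is bounded in $L^2(B(0,1/\theta))$, and in this disc $Z_\theta$ vanishes near the set $\{|x|\ge1+3\theta,\ y=0\}$. So $Z_\theta$ is bounded in $H^2_{loc}$. Let $Z$ be a weak limit and let $\Sigma=\{|x|\ge1,\ y=0\}$. Then $\nabla^2Z\in L^2(\R^2)$, and the traces of $Z$ and $\nabla Z$ vanish on $\Sigma$. Also $Z$ is biharmonic off $\Sigma$, because the rescalings of $F$ converge smoothly to $y$ there.

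Let $A_r$ be the union of the two annuli of radii $r$ and $2r$ about $(\pm1,0)$ and of the annulus of radii $1/r$ and $2/r$ about $0$. Let $\chi_r$ be a standard cut-off with gradient supported in $A_r$, vanishing near $(\pm1,0)$ and near infinity. Then $\chi_rZ\in H^2_0(\R^2\setminus\Sigma)$. Each of the circles which make up $A_r$ meets $\Sigma$. Testing the equation with $\chi_rZ$ and using Wirtinger's inequality on these circles, we get
$$\int\chi_r|\nabla^2Z|^2\le C\int_{A_r}|\nabla^2Z|^2\longrightarrow0\qquad(r\to0).$$
So $Z$ is affine, hence zero, and the claim follows.

For $y\ge\tau$ the mean of $V$ in $x$ is an affine function of $y$. Therefore
$$2\pi m_\theta=\int_{-\pi}^\pi\partial_yF(x,\tau)\,dx+\theta\int_{-2}^2\partial_yZ_\theta(x,\theta)\,dx .$$
The last integral differs by $O(\sqrt\theta)$ from the same integral on $\{y=0\}$, so it tends to $0$ by the claim. On the line $y=\tau$, the function $\partial_yF-1$ is $O(\tau/\rho)$ and vanishes for $|x|\ge2\theta$. Hence the first integral is $2\pi+O(\theta^2|\log\theta|)$. This proves (\ref{slope}).

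\medskip
\noindent{\bf Step 3: Reduction of the tangential derivative.} {\it We have}
\begin{equation}\label{red}
\Theta(\tfrac12,\beta)\le\Theta(\tfrac14,\beta')\qquad\text{whenever }\beta'>\beta .
\end{equation}

Let $\alpha\le\frac12$ and $(D,f,b)\in\mathcal C(\alpha,\beta)$. Choose a smooth function $\chi:\partial D\to[0,1]$, equal to $1$ on $\mathrm{supp}\,b$ and supported in $\{|f'|<\alpha\}$. Choose also a smooth odd $2\pi$-periodic function $\psi(x)$ with $\psi'=-1$ for $\theta\le|x|\le\pi$ and $|\psi'|\le4/\theta$ everywhere. On the cell of step 2 we apply lemma \ref{hom} with
$$(\psi_1,c_1)=(0,c),\quad k_1=\frac b{m_\theta},\qquad\qquad(\psi_2,c_2)=(\psi,0),\quad k_2=\frac\theta8\chi f' .$$
The second pair is odd and has slope zero, so $u_\delta$ converges to the solution with data $(f,b)$.

Here $p=(1+\frac\theta8\chi\psi')f'$. Thus $|p|\le\frac34$ on the support of $\chi$, and $p=f'$ elsewhere, so (\ref{lip}) applies. On the support of $b_\delta$ we have $\chi=1$ and $\psi'=-1$, that is $p=(1-\frac\theta8)f'$. Consequently
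$$\Theta(\alpha,\beta)\le\Theta\big((1-\tfrac\theta8)\alpha,\ \beta/m_\theta\big).$$
We iterate this inequality $j=\lceil8\log2/\theta\rceil$ times, starting from $\alpha=\frac12$. We have $(1-\frac\theta8)^j\le\frac12$, and $m_\theta^j\to1$ as $\theta\to0$ by (\ref{slope}). This proves (\ref{red}).

\medskip
\noindent{\bf Step 4: Smooth domains with large constants.} {\it For every $j$ there are a smooth Jordan domain $D_j$, a point $p_j\in D_j$ and $\varphi_j\in C_c^\infty(\R^2)$ such that}
\begin{equation}\label{large}
|\nabla\varphi_j|\le1\ \text{ on }\R^2,\qquad|\nabla\Sol_{D_j}\varphi_j(p_j)|>j .
\end{equation}

Let $B>2$ and let $q$ be given by step 1. For $\beta\le B/2$, (\ref{red}) and (\ref{corr}) give
$$\Theta(\tfrac12,\beta)\le\Theta(\tfrac14,\beta/\sqrt q)\le\Theta(\tfrac12,\sqrt q\,\beta).$$
By iteration and (\ref{low}), $B/8\le\Theta(\frac12,B/2)\le\Theta(\frac12,1)$. Since $B$ is arbitrary, $\Theta(\frac12,1)=\infty$.

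It remains to extend the data of a triple $(D,f,b)\in\mathcal C(\frac12,1)$. Extend $f$ to a $1$-Lipschitz function on $\R^2$, and let $f_r$ be its mollification at scale $r$. With a fixed cut-off $\chi$ equal to $1$ near $0$, set
$$\varphi=\chi(t/r)\big(f(s)+tb(s)\big)+\big(1-\chi(t/r)\big)f_r .$$
The two functions being glued differ by at most $Cr$ where $\chi(t/r)\neq0$. So, for small $r$, $|\nabla\varphi|$ is bounded by an absolute constant. Subtracting a constant, cutting off far from $D$ and normalizing, we obtain (\ref{large}).

\medskip
\noindent{\bf Step 5: A single domain.}

Property (\ref{large}) is invariant under translations and under the scaling $\varphi\mapsto\varphi(\lambda\,\cdot)/\lambda$. We may thus assume that the $D_j$ shrink to the origin and lie in disjoint closed vertical strips, ordered from right to left. Join a leftmost point of $\partial D_j$ to a rightmost point of $\partial D_{j+1}$ by a segment, and thicken it to a thin channel. The union $\Omega$ of the $D_j$ and of the channels is a Jordan domain.

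Fix $j$. The function $z=\Sol_\Omega\varphi_j-\varphi_j$, extended by zero, is bounded in $H^2(\R^2)$ independently of the widths of the channels. Let the widths of the channels attached to $D_j$ tend to zero, the others varying arbitrarily. Any weak limit of $z$ vanishes almost everywhere in an exterior collar of $D_j$, so its restriction to $D_j$ belongs to $H^2_0(D_j)$. Hence $\Sol_\Omega\varphi_j\to\Sol_{D_j}\varphi_j$ in $C^\infty_{loc}(D_j)$. So there is $w_j>0$ such that $|\nabla\Sol_\Omega\varphi_j(p_j)|>j$ as soon as these widths are at most $w_j$. We give the $j$th channel a width at most $\min(w_j,w_{j+1})$. By lemma \ref{classical} the functions $\Sol_\Omega\varphi_j$ are classical solutions, so (\ref{MA}) fails in $\Omega$.

Finally, let $\overline B$ be a closed disc containing $\Omega$, and suppose that (\ref{DP}) is solvable for every $\varphi\in C^1(\overline B)$. By uniqueness, $\varphi\mapsto u-\varphi$ is a linear map into the Banach space of $C^1$ functions on $\Omega$ which vanish at $\partial\Omega$ together with their gradients. Its graph is closed, so it is bounded. This is contradicted by the data $\varphi_j-\varphi_j(0)$. Since functions of $C^1(\overline B)$ extend to $C^1(\R^2)$, theorem \ref{t1} is proved.\hfill$\blacksquare$

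\section{Proof of theorem \ref{t2}}

Part i) was proved in section 1. The other two parts follow from an estimate for data with a single scale.

\begin{prop}\label{one}
Let $\Omega\subset B(0,1)$ be a domain and let $0<\ell\le1$. Let $\varphi\in C^\infty(\R^2)$ satisfy $|\nabla^j\varphi|\le\ell^{1-j}$ in $\Omega$ for $0\le j\le4$. Then, for every $\gamma\in(0,1)$,
$$\|\nabla\Sol_\Omega\varphi\|_{L^\infty(\Omega)}\le C_\gamma\,\ell^{-\frac12-3\gamma}.$$
If $\Omega$ is simply connected, then $\|\nabla\Sol_\Omega\varphi\|_{L^\infty(\Omega)}\le C$, with $C$ absolute.
\end{prop}

\noindent{\it Proof of proposition \ref{one}.}
By exhaustion we may assume that $\Omega$ is smooth. Let $K=\R^2\setminus\Omega$ and $L=\{x\in\Omega:d(x)\le\ell\}$. We multiply $\varphi$ by a cut-off at scale $\ell$, equal to $1$ near $K$ and to $0$ on $\Omega\setminus L$. This does not change $\Sol_\Omega\varphi$, and it preserves the bounds on $\varphi$ up to a constant.

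Let $z=\Sol_\Omega\varphi-\varphi$ and $P=P[z]$. Both are smooth in $\overline\Omega$ and vanish on $\partial\Omega$ together with their gradients. Extended by zero they belong to $C^{1,1}(\R^2)$, and by (\ref{mir})
\begin{equation}\label{eqP}
\Delta P=16|\partial^2z|^2+z\Delta^2\varphi\qquad\text{a.e. in }\R^2 .
\end{equation}
Set $M=\max_{\R^2}P$ and $N=1+\sup_\Omega(|z|/d+|\nabla z|)$, which is finite. Since $d^3|\Delta^2z|\le C$, lemma \ref{schwarz} gives
\begin{equation}\label{NM}
N^2\le C(1+M).
\end{equation}
We have to bound $N$, so we may assume $M>0$.

\medskip
\noindent{\bf Step 1: A mean value inequality.}

Fix a smooth radial probability density $\kappa$, positive in $B(0,1)$ and zero outside. Let $g_*=\frac1{2\pi}(\kappa*\log|\cdot|-\log|\cdot|)$. Then $\Delta g_*=\kappa-\delta_0$, and $g_*$ is positive in $B(0,1)$ and zero outside. For a disc $B(x_0,R)$ put
$$g=g_*\Big(\frac{\cdot-x_0}R\Big),\qquad\kappa_R=R^{-2}\kappa\Big(\frac{\cdot-x_0}R\Big),$$
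$$\Lambda=\log(3+R/\ell),\qquad J=1+\ell^{-2}|L\cap B(x_0,R)| .$$
We claim that
\begin{equation}\label{mean}
P(x_0)+8\int g|\partial^2z|^2\le\int\kappa_RP+E,\qquad E=C\Lambda^2\big(J+N\sqrt J\big).
\end{equation}

Since $\int\kappa_RP-P(x_0)=\int g\Delta P$, by (\ref{eqP}) we must estimate $\int gz\Delta^2\varphi$. With a cut-off at scale $\ell$, write $g=g_0+g_1$, where both terms are nonnegative, $g_0$ is supported in $B(x_0,2\ell)$, and
$$|\nabla^jg_1|\le C\Lambda(\ell+|x-x_0|)^{-j},\qquad0\le j\le2 .$$
On $L$ we have $|z|\le N\ell$, so $g_0$ contributes at most $CN\Lambda$. For $g_1$ we use $\Delta^2=16\partial^2\bar\partial^2$ and integrate by parts:
\begin{align*}
\Big|\int g_1z\Delta^2\varphi\Big|&=16\Big|\int_L\partial^2(g_1z)\,\bar\partial^2\varphi\Big|\\
&\le8\int g|\partial^2z|^2+C\int_L\Big(\frac{g_1}{\ell^2}+\frac N\ell|\nabla g_1|+N|\nabla^2g_1|\Big).
\end{align*}
The three terms of the last integral are at most $C\Lambda J$, $C\Lambda N\sqrt J$ and $C\Lambda^2N$. For the second we used that $\int_Y|x-x_0|^{-1}dx\le C|Y|^{1/2}$ for every measurable set $Y$. This proves (\ref{mean}).

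Suppose now that $B(x_0,R/2)$ contains a disc $B$ of radius $\rho$ to which lemma \ref{coer} applies. On $B$, both $g$ and $R^2\kappa_R$ are bounded below by a positive constant. Since $M-P\ge0$, for small $\sigma>0$ we get
$$\int\kappa_RP\le M-\frac{2\sigma}{|B|}\int_B(M-P)\le(1-2\sigma)M+8\int g|\partial^2z|^2 .$$
Hence
\begin{equation}\label{gain}
P(x_0)\le(1-2\sigma)M+E,
\end{equation}
where $\sigma\in(0,\frac12)$ depends only on $R/\rho$ and on the constant of lemma \ref{coer}.

\medskip
\noindent{\bf Step 2: The simply connected case.}

By (\ref{eqP}), $P$ is subharmonic in $\{d>\ell\}$, so it attains its maximum at some $x_0\in L$. Let $B$ be the disc of radius $\ell$ centered at a boundary point nearest to $x_0$. Every circle with that center meets $K$, so $B$ satisfies a) of lemma \ref{coer}. Taking $R=4\ell$ in (\ref{gain}), we get $M\le CN$. With (\ref{NM}) this gives $N\le C$.

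\medskip
\noindent{\bf Step 3: Thick and thin discs.}

From now on $\Omega$ is arbitrary and constants may depend on $\gamma$. We consider the discs $B(y,\rho)$ with $\rho\in\{\ell,2\ell,4\ell,\dots\}$ and $y\in\rho\Z^2$, which we call dyadic. Let $\eta$ be a small negative power of $2$. A dyadic disc is \emph{thin} if its intersection with $K$ lies in the $\eta\rho$-neighborhood of a circle or line, and \emph{thick} otherwise. Thick discs satisfy b) of lemma \ref{coer}.

If $B(y,\rho)$ is thin and $\eta\rho\ge\ell$, then $K\cap B(y,\rho)$ is covered by at most $C_0/\eta$ dyadic discs of radius $\eta\rho$, with $C_0$ absolute. We fix $\eta$ so small that $C_0\le\eta^{-\gamma}$ and that dyadic discs contained in $K$ are thick. Iterating this covering, as in \cite{MV}, gives the following statement.

\smallskip
$(\ast)$ {\it Let $r\le R$. If all dyadic discs of radius at most $r$ with center in $\overline B(x_0,R+2r)$ are thin, then $J\le C(R/r)^2(1+R/\ell)^{1+\gamma}$.}

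\smallskip
This is clear if $r<\ell$. Otherwise, cover $K\cap\overline B(x_0,R+\ell)$ by $C(R/r)^2$ dyadic discs of radius in $(r/2,r]$. Subdivide $j$ times, keeping only the discs which meet this set, until the radius lies in $[\ell,\ell/\eta)$. The number of discs is multiplied by at most $\eta^{-j(1+\gamma)}\le(r/\ell)^{1+\gamma}$. Their doubles cover $L\cap B(x_0,R)$, and $(\ast)$ follows.

Let $a=\gamma^{-1/2}$ and $A=16a$. A thick disc $B(y,\rho)$ is called \emph{minimal} if no thick disc of smaller radius has its center within $A\rho$ of $y$. Passing repeatedly to smaller thick discs, we see that for every thick disc $B(y,\rho)$ there is a minimal one of radius at most $\rho$ with center within $2A\rho$ of $y$. In particular, since $K\supset\R^2\setminus B(0,1)$, there is a minimal disc with $|y|+\rho\le C$.

\medskip
\noindent{\bf Step 4: The general case.}

Let $\sigma$ be the constant in (\ref{gain}) for thick discs and $R/\rho=10a$. Set $w_{y,\rho}(x)=(\rho^2+|x-y|^2)^{-\gamma/2}$, and maximize
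$$P(x)+\sigma M\ell^\gamma w_{y,\rho}(x)$$
over all $x\in\R^2$ and all minimal discs $B(y,\rho)$. The supremum exceeds $M$, and the second term is at most $\sigma M$. So only points of $\overline\Omega$ and finitely many discs are relevant, and the maximum is attained, at $x_0$ and $B(y,\rho)$ say. We have $P(x_0)\ge(1-\sigma)M$ and $x_0\in\Omega$. Moreover $B(y,\rho)$ minimizes $\rho^2+|x_0-y|^2$ among the minimal discs, so this quantity is at most $C$.

Assume first that $|x_0-y|\le4a\rho$. Take $R=10a\rho$. Then $B(y,\rho)\subset B(x_0,R/2)$, and (\ref{gain}) gives $\sigma M\le E$. By the minimality of $B(y,\rho)$, $(\ast)$ applies with $r=\rho/2$.

Assume next that $|x_0-y|>4a\rho$. Take $R=|x_0-y|/4$. On $B(x_0,R)$ we have $\gamma|x-y|^2\ge9\rho^2$, so
$$\Delta w_{y,\rho}=\gamma\,\frac{\gamma|x-y|^2-2\rho^2}{(\rho^2+|x-y|^2)^{2+\gamma/2}}\ge cR^{-2-\gamma}.$$
Thus $\int\kappa_Rw_{y,\rho}-w_{y,\rho}(x_0)\ge cR^{-\gamma}\ge c$. The maximality of $x_0$ gives $\int\kappa_RP\le P(x_0)-cM\ell^\gamma$, and (\ref{mean}) yields $cM\ell^\gamma\le E$. This time $(\ast)$ applies with $r=R/(2A+1)$. Indeed, a thick disc of radius at most $r$ with center within $R+2r\le2R$ of $x_0$ would give a minimal disc $B(y',\rho')$ with
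$$\rho'+|x_0-y'|\le2R+(2A+1)r=3R<|x_0-y| ,$$
contrary to the choice of $B(y,\rho)$.

In both cases $M\le C\ell^{-\gamma}E$ and $R\le C$. Hence $J\le C\ell^{-1-\gamma}$ and $\Lambda^2\le C\ell^{-\gamma}$. By (\ref{NM}),
$$N^2\le C\ell^{-2\gamma}\big(J+N\sqrt J\big),$$
and therefore $N\le C\ell^{-2\gamma}\sqrt J\le C\ell^{-\frac12-3\gamma}$.\hfill$\square$

\medskip
\noindent{\it Proof of theorem \ref{t2}, ii) and iii).}
Subtracting an affine function, we may assume that $\varphi$ and $\nabla\varphi$ vanish at $0$. Let $\varphi_k$ be the convolution of $\varphi$ with a radial mollifier at scale $2^{-k}$. Put $\psi_0=\varphi_0$ and $\psi_k=\varphi_k-\varphi_{k-1}$. Radial mollifiers reproduce affine functions, so
$$|\nabla^j\psi_k|\le C\omega(2^{-k})\,2^{-k(1-j)}\qquad\text{in }B(0,1),\quad0\le j\le4 .$$
Let $z_k=\Sol_\Omega\psi_k-\psi_k$.

In case ii), proposition \ref{one} gives $\|\nabla z_k\|_\infty\le C\omega(2^{-k})$. By lemma \ref{classical}, $z_k$ and $\nabla z_k$ vanish at $\partial\Omega$. So $\sum z_k$ converges uniformly together with its gradient, and $u=\varphi+\sum z_k$ is a classical solution with the required bound. It is unique by i).

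In case iii), we get $\|\nabla z_k\|_\infty\le C_\gamma[\nabla\varphi]_{C^\alpha}2^{-k(\alpha-\frac12-3\gamma)}$, which is summable for small $\gamma$. Since $\varphi_k\to\varphi$ in $H^2(\Omega)$, the sum of the $z_k$ is $\Sol_\Omega\varphi-\varphi$.\hfill$\blacksquare$

\medskip
The exponent $\frac12$ is already critical for a clamped disc whose deflection is prescribed at finitely many points.

\begin{prop}\label{sharp}
For every $N\ge1$ there are a finite set $Y\subset B=B(0,1)$ and $\varphi\in C_c^\infty(B)$ such that $\|\varphi\|_{C^{1,1/2}}\le C$, with $C$ absolute, and $\|\nabla\Sol_{B\setminus Y}\varphi\|_\infty>N/2$.
\end{prop}

\begin{proof}
Let $I=(-\frac12,\frac12)$, and let $\psi\in C_c^\infty(-\frac14,\frac14)$ satisfy $[\psi']_{C^{1/2}}\le1$. Fix $\chi\in C_c^\infty(B)$ equal to $1$ on $B(0,\frac34)$, and set $\varphi=\psi(x_1)\chi$. Let $Y_j$ be increasing finite subsets, with dense union, of the $1$-Lipschitz graph $\Gamma=\{(t,\psi(t)/N):t\in I\}$. The smooth function $Nx_2\chi-\varphi$ vanishes on $Y_j$, so logarithmic cut-offs show that it belongs to $H^2_0(B\setminus Y_j)$. Hence $u_j=\Sol_{B\setminus Y_j}\varphi$ satisfies $\|u_j\|_{H^2(B)}\le CN$.

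Suppose that $|\nabla u_j|\le N/2$ for all $j$. A weak limit $u$ satisfies the same two bounds, and $u=\varphi$ on $\Gamma$. The trace $(p_1,p_2)$ of $\nabla u$ on $\Gamma$ is then bounded by $N/2$ and has norm at most $CN$ in $H^{1/2}(I)$. Differentiating along $\Gamma$ gives $p_1+p_2\psi'/N=\psi'$, that is
$$\psi'=\frac{p_1}{1-p_2/N}.$$
The right side is a $4$-Lipschitz function of $(p_1,p_2)$ on the disc of radius $N/2$. So $[\psi']_{H^{1/2}(I)}\le CN$, with $C$ absolute. But this seminorm is unbounded under our assumptions on $\psi$: take a fixed small cut-off times the partial sums of $\sum_k2^{-3k/2}\sin(2^kt)$. For a suitable $\psi$ we thus reach a contradiction.
\end{proof}

\section{The maximum speed of a plane Stokes flow}

In a simply connected domain, the velocities $v$ which solve the Stokes system $\Delta v=\nabla p$, $\mathrm{div}\,v=0$ are exactly the fields $\nabla^\perp u$ with $u$ biharmonic. The results above therefore show that flows driven by a sliding wall behave differently from flows which cross the boundary.

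\begin{thm}
There is an absolute constant $C$ with the following property. If $D$ is a smooth Jordan domain and $v\in C(\overline D)$ is a Stokes flow tangent to $\partial D$, then
$$\max_{\overline D}|v|\le C\max_{\partial D}|v| .$$
On the other hand, for every $N$ there are a smooth Jordan domain $D$ and a smooth divergence free field $w$ on $\R^2$, with $|w|\le1$ everywhere, such that the Stokes flow in $D$ equal to $w$ on $\partial D$ has maximum speed larger than $N$.
\end{thm}

\begin{proof}
In the first case the stream function is constant on $\partial D$, and theorem \ref{t2}, i) applies after a rescaling. For the second statement take $w=\nabla^\perp\varphi_j$ in (\ref{large}).
\end{proof}

\noindent{\bf Remark.} For simply connected domains, theorems \ref{t1} and \ref{t2} place the critical regularity of $\nabla\varphi$ between continuity and Dini continuity. We have not determined the optimal modulus.

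\end{document}
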